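\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Complete stable surfaces in $\E(\kappa,\tau)$]{On the classification of complete stable constant mean curvature surfaces in $\E(\kappa,\tau)$}
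\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete two-sided stable surfaces with constant mean curvature $H$ immersed in $\E(\kappa,\tau)$ when $4H^2+\kappa\geq0$, with no assumption on their conformal type, area growth or embeddedness. If $4H^2+\kappa>0$, the only ones are the slices of $\s^2\times\R$, as conjectured by Meeks, P\'erez and Ros. If $4H^2+\kappa=0$, they are vertical cylinders or entire graphs. In particular, there are none in the Berger spheres, those in $\h^2\times\R$ satisfy $|H|\leq\frac12$, and those in the Heisenberg group are the vertical planes and the entire minimal graphs. The proof uses a positive Jacobi function to build connections with positive curvature on a circle bundle over the surface, and then estimates their holonomy.
\end{abstract}

\maketitle

\section{Introduction}

The simply-connected homogeneous $3$-manifolds with $4$-dimensional isometry group form a family $\E(\kappa,\tau)$, $\kappa\neq4\tau^2$. Each of them is the total space of a Killing submersion over the surface $\M^2(\kappa)$ of constant curvature $\kappa$, with constant bundle curvature $\tau$ and unit vertical Killing field $\xi$, see~\cite{Dan,Man}. The family consists of $\s^2\times\R$, $\h^2\times\R$, the Berger spheres, the Heisenberg group $\Nil$ and the universal cover of $\mathrm{Sl}_2(\R)$. The behavior of surfaces with constant mean curvature $H$ ($H$-surfaces) depends on the sign of $4H^2+\kappa$. For instance, $H$-spheres exist exactly when this number is positive.

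All surfaces in this paper are connected, immersed and two-sided, with unit normal $N$ and shape operator $A$.

\begin{definition}
An $H$-surface $\Sigma$ is \emph{stable} if its Jacobi operator $L=\Delta+|A|^2+\Ric(N)$ satisfies $\int_\Sigma fLf\leq0$ for all $f\in\mathcal C_0^\infty(\Sigma)$. Equivalently~\cite{FCS}, there is a function $u>0$ with $Lu=0$.
\end{definition}

The \emph{angle function} $\nu=\langle N,\xi\rangle$ satisfies $L\nu=0$, so vertical graphs are stable. For $4H^2+\kappa=0$ there are many entire graphs~\cite{FM}, and the vertical cylinders over curves of geodesic curvature $2H$ are stable too. This leads to two well-known conjectures, see~\cite{MePR,MaPR,MR,DMR}. The first says that there are no complete stable $H$-surfaces with $4H^2+\kappa>0$ other than the slices of $\s^2\times\R$. The second, usually stated in $\Nil$, says that the above examples are the only ones with $4H^2+\kappa=0$.

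Nelli and Rosenberg~\cite{NR} and Rosenberg~\cite{Ros} proved the first conjecture in the range $3H^2+\kappa>\tau^2$, which is $|H|>1/\sqrt3$ in $\h^2\times\R$. Manzano, P\'erez and Rodr\'iguez~\cite{MaPR} improved this bound by a non-explicit amount, and proved both conjectures for parabolic surfaces. The case $\nu\in L^2(\Sigma)$ was treated by Espinar~\cite{Esp} and by Manzano and Nelli~\cite{MN}. Very recently, Manzano~\cite{Man26} completed the classification under quadratic area growth. These hypotheses are restrictive, since many entire minimal graphs in $\Nil$ satisfy none of them. Our purpose is to prove both conjectures in full.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a complete stable $H$-surface in $\E(\kappa,\tau)$ with $4H^2+\kappa\geq0$. Then one of the following holds:
\begin{itemize}
\item[a)] $\tau=H=0$, $\kappa>0$, and $\Sigma$ is a slice of $\s^2(\kappa)\times\R$.
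\item[b)] $4H^2+\kappa=0$, and $\Sigma$ is either an entire vertical graph or a vertical cylinder over a complete curve of geodesic curvature $2H$.
\end{itemize}
\end{theorem}

Our argument has a parallel in the description of Killing submersions in~\cite{Man}. There it is shown that the bundle curvature over a disk can be prescribed at will, and that its integral measures how far the horizontal lift of the boundary is from closing up~\cite[Proposition~3.3]{Man}. We work with a circle bundle over $\Sigma$ itself, allowing the horizontal distribution to vary along the fibers. From a positive Jacobi function $u$ we construct a family of connections $\eta^{(\sigma)}$, $\sigma>0$, on the unit tangent bundle with the following properties:
\begin{itemize}
\item All of them have positive curvature.
\item If $\sigma$ is small, the holonomy around a small disk exceeds a full turn, unless $\nu/u$ is constant.
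\item If $\sigma$ is large, the holonomy around a given disk is less than a full turn.
\end{itemize}
Completeness lets us pass slowly from small to large $\sigma$ while keeping the curvature positive. Since the holonomy then increases with the disk, $\nu/u$ must be constant.

For large $\sigma$ the construction is a reformulation of the classical scalar curvature argument of~\cite{FCS,Ros}. The use of a slowly varying parameter which becomes large at the boundary is borrowed from Gromov's $\mu$-bubbles~\cite{Gro}, and the monotonicity of the holonomy is familiar from the theory of confoliations~\cite{ET}. The new ingredient is the connection for small $\sigma$.

Section~\ref{sec:conn} deals with connections on circle bundles, and Section~\ref{sec:structure} with the structure equations of a stable surface. The family $\eta^{(\sigma)}$ is constructed in Section~\ref{sec:existence}. In Section~\ref{sec:char} we prove Theorem~\ref{thm:main} and deduce a distance estimate and a Bernstein-type result.

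\section{Connections on the unit tangent bundle}\label{sec:conn}

\subsection{The curvature}
Let $\Sigma$ be an oriented Riemannian surface. We identify $2$-forms with functions through the area form, and write $*$ for the $\frac\pi2$-rotation of $1$-forms, so $B\wedge C=\langle *B,C\rangle$. Given a local positive orthonormal frame $\{E_1,E_2\}$, unit vectors are written as $\zeta=\cos\alpha\,E_1+\sin\alpha\,E_2$, and we put $x=\cos\frac\alpha2$ and $y=\sin\frac\alpha2$.

\begin{definition}
A \emph{connection} is a plane field on the unit tangent bundle given in each frame by $\df\alpha=\eta$, where
\[\eta=x^2\eta_++2xy\,\eta_\circ+y^2\eta_-\]
for some locally Lipschitz $1$-forms $\eta_+,\eta_-,\eta_\circ$. We write $\eta=(\eta_+,\eta_-,\eta_\circ)$. Its \emph{curvature} is $R=\df\eta+\eta\wedge\p_\alpha\eta$, where $\df$ is taken with $\alpha$ fixed.
\end{definition}

The function $R$ is defined almost everywhere. It is the vertical component of the bracket of the horizontal lifts of $E_1$ and $E_2$, so its sign is preserved by orientation-preserving changes of the fiber coordinate. A computation gives $R=x^2R_++2xyR_\circ+y^2R_-$, with
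\begin{equation}\label{eqn:R}
R_\pm=\df\eta_\pm\pm\eta_\pm\wedge\eta_\circ,\qquad R_\circ=\df\eta_\circ+\tfrac12\,\eta_+\wedge\eta_-.
\end{equation}

\begin{remark}\label{rmk:gauge}~
\begin{enumerate}
\item If $\eta$ does not depend on $\alpha$, the metric $\df s_\Sigma^2+(\df\alpha-\eta)^2$ defines a Killing submersion over $\Sigma$ with bundle curvature $R/2$, up to sign. The Levi-Civita connection is $\eta=-\varpi$, where $\nabla E_1=\varpi E_2$.
\item Given a function $f>0$, the change $\tan\frac{\alpha'}2=f\tan\frac\alpha2$ transforms $(\eta_+,\eta_-,\eta_\circ)$ into $(f\eta_+,f^{-1}\eta_-,\eta_\circ+\df\log f)$.
\end{enumerate}
\end{remark}

The following inequality will be used to check that $R>0$.

\begin{lemma}\label{lem:split}
Let $Y_+,Y_-,B_+,B_-$ be $1$-forms with $B_+\wedge B_-=0$, and let $|\theta|<1$. Then
\begin{multline*}
x^2|Y_+|^2+y^2|Y_-|^2+2xy\,(\theta\,Y_+\wedge Y_-+Y_+\wedge B_++Y_-\wedge B_-)\\
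\geq-\frac{x^2|B_-|^2+y^2|B_+|^2}{1-\theta^2}.
\end{multline*}
\end{lemma}

\begin{proof}
After minimizing in $Y_-$, the left-hand side becomes
\[(1-\theta^2)x^2|Y_+|^2+2x\langle Y_+,x\theta B_--y*B_+\rangle-x^2|B_-|^2.\]
Now minimize in $Y_+$ and use that $\langle B_-,*B_+\rangle=0$.
\end{proof}

\subsection{The horizontal lift of a closed curve}
Let $D\subset\Sigma$ be a smooth closed disk with a global frame, and let $\Gamma$ parametrize $\p D$ positively. Solving $\alpha'=\eta(\Gamma')$ once around $\p D$ defines the \emph{holonomy} $\Phi_D:\R\to\R$, an increasing homeomorphism which commutes with the translation by $2\pi$. We say that $D$ \emph{makes a full turn} if $\Phi_D(\alpha)\geq\alpha+2\pi$ for all $\alpha$. This depends neither on the base point nor on the fiber coordinate, because changing them conjugates $\Phi_D$ by a homeomorphism commuting with that translation.

The next result takes the place of~\cite[Proposition~3.3]{Man}.

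\begin{proposition}\label{prop:holonomy}
Suppose that $R$ is bounded below by a positive constant almost everywhere over a neighborhood of $D$. If a smooth closed disk $D_0\subset\mathrm{int}(D)$ satisfies $\Phi_{D_0}(\alpha)>\alpha+2\pi$ for all $\alpha$, then $D$ makes a full turn.
\end{proposition}

\begin{proof}
Mollify $\eta_\pm$ and $\eta_\circ$ in a chart. Mollification commutes with $\df$, and both the quadratic terms in~\eqref{eqn:R} and the holonomies converge uniformly. Hence we may assume that $\eta$ is smooth.

Take positive coordinates $(s,t)\in[0,1]\times\s^1$ on the annulus between $\p D_0=\{s=0\}$ and $\p D=\{s=1\}$. Carry the fiber coordinate over $\p D_0$ along the horizontal lifts of the curves $t=\text{const}$. In this coordinate the plane field is $\df\alpha=a(s,t,\alpha)\,\df t$, and $R>0$ means $\p_sa>0$. By comparison of ordinary differential equations, the holonomy around $\{s\}\times\s^1$ increases with $s$.
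\end{proof}

\section{The structure equations of a stable surface}\label{sec:structure}

Throughout Sections~\ref{sec:structure} and~\ref{sec:existence}, $\Sigma$ is a complete stable \emph{minimal} surface in $\E(\kappa,\frac12)$ with $\kappa\geq0$, and $u>0$ satisfies $Lu=0$. The general case will be reduced to this one.

By the curvature estimate of Rosenberg, Souam and Toubiana~\cite{RST}, a stable $H$-surface in a complete $3$-manifold of bounded curvature has $|A|$ uniformly bounded at distance at least one from its boundary. Thus $|A|$ is bounded on $\Sigma$. By the Harnack inequality and interior elliptic estimates, so is the $1$-form
\[X=*\,\df\log u.\]

We will always work on the set $\{\nu\geq0\}$. On $\{\nu\leq0\}$ the same formulas are used with $-\xi$ in place of $\xi$. Let us write
\[\nu=\sin l,\qquad c=\cos l,\qquad T=\tan l,\qquad 0\leq l\leq\tfrac\pi2.\]
The set $\{c=0\}$ has measure zero, because $\Sigma$ is analytic and the horizontal distribution is not integrable. Away from it we take the positive frame with $E_2=-\xi^\top/c$, its coframe $\{\omega_1,\omega_2\}$, and we define
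\[\lambda=*\,\df l=-q\,\omega_1+z\,\omega_2.\]
Note that $\df l\wedge B=\langle\lambda,B\rangle$, $\omega_1\wedge B=\langle\omega_2,B\rangle$ and $\lambda\wedge\omega_2=-q$.

Let $J$ be the $\frac\pi2$-rotation of $T\Sigma$. The compatibility equations~\cite{Dan} include
\begin{gather*}
\nabla_V\xi^\top=\nu(AV-\tfrac12JV),\qquad \df\nu(V)=-\langle AV-\tfrac12JV,\xi^\top\rangle,\\
K=\det A+\tfrac14+(\kappa-1)\nu^2.
\end{gather*}
The first two give $AE_1=-qE_1+(z+\frac12)E_2$, so $\lambda$ is bounded, and $\varpi=T(\lambda+\omega_2)$. Since $\Ric(N)=\kappa c^2+\nu^2-\frac12$, we get
\[L=\Delta+|\lambda|^2+G,\qquad G=|\lambda|^2+2z+\nu^2+\kappa c^2.\]
From $L\nu=Lu=0$ and $\df\varpi=-K$ we obtain
\begin{equation}\label{eqn:structure}
\begin{aligned}
\df\omega_1&=-Tq,&\df\omega_2&=T(z+1),&\df\varpi&=|\lambda|^2+z+(1-\kappa)\nu^2,\\
\df\lambda&=-TG,&\df X&=-|X|^2-|\lambda|^2-G.
\end{aligned}
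\end{equation}
It follows that $\df(c\,\omega_2)=\nu$, and that the form $\beta=(\lambda+\nu^2\omega_2)/c$ satisfies $\df\beta=-\kappa\nu$ and $\omega_1\wedge\beta=\df(\nu\omega_2)$. These identities immediately give the following formulas, where primes denote derivatives with respect to $l$.

\begin{lemma}\label{lem:blocks}
Given $\delta>0$, let $\mathcal D_\pm\Omega=\df\Omega\mp2\delta\,\omega_1\wedge\Omega$. Given $F(l)$ with $F''=-F$, let $\Theta_F=-F^2X+FF'\lambda$. Then
\begin{gather*}
\mathcal D_\pm\Theta_F=|FX-F'\lambda\pm\delta F\omega_2|^2-\delta^2F^2+F(F-TF')\,G,\\
\mathcal D_\pm\lambda=-TG\mp2\delta z,\qquad \mathcal D_\pm(c\,\omega_2)=\nu\mp2\delta c,\\
\mathcal D_\pm(\beta\pm2\delta\nu\omega_2)=-(\kappa+4\delta^2)\nu.
\end{gather*}
Moreover, if $I$ and $P$ are functions of $T$, then
\[\mathcal D_-\Bigl(\frac Pc\lambda+Ic\,\omega_2\Bigr)=\frac{P_T}{c^3}|\lambda|^2+\frac{I_T-2P(T-\delta)}{c}\,z+c\bigl(I(T+2\delta)-PT^3\bigr)-\kappa P\nu.\]
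\end{lemma}

\begin{remark}\label{rmk:gluing}
Replacing $\xi$ by $-\xi$ changes the signs of $\omega_1$, $\omega_2$, $l$ and $\lambda$, fixes $X$ and $\varpi$, and turns $\alpha$ into $\alpha+\pi$. Suppose that $\eta_\pm$ are combinations of $X,\lambda,\omega_2$ and that $\eta_\circ$ is a combination of $\omega_1,\df l$, with coefficients depending on $l$. Then the connection is continuous across $\{\nu=0\}$ provided that, at $l=0$, $\eta_-$ is obtained from $\eta_+$ by changing the signs of $\lambda$ and $\omega_2$.
\end{remark}

\section{Existence of connections with positive curvature}\label{sec:existence}

In this section the curvatures are regarded as explicit functions of $\alpha$, $l\in[0,\frac\pi2]$ and the components of $X$ and $\lambda$. We will show that they are positive for all values of these variables.

\subsection{Definition of the connections}
Let us fix the functions
\[f=1+\tfrac13\max\{1-\tfrac67T,0\}^2,\qquad\gamma=-f'/f.\]
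Given $0<\delta\leq\frac12$, we put $F_\pm=\nu\pm\delta c$ and
\begin{equation}\label{eqn:outer}
\Omega_\pm=\Theta_{F_\pm}\pm\delta\lambda-\delta(\beta\pm2\delta\nu\omega_2)-2\delta^3c\,\omega_2.
\end{equation}
This defines $\Omega_+$ for all $l$, and $\Omega_-$ in the \emph{outer region} $T\geq\frac73\delta$. In the \emph{inner region} $T\leq\frac73\delta$ we write $t=T/\delta$ and $\varphi=1-\frac37t$, and take instead
\begin{equation}\label{eqn:inner}
\Omega_-=\Theta_{4\delta c/3}+\tfrac\delta3\lambda-\delta(\beta-2\delta\nu\omega_2)-2\delta^3c\,\omega_2+\tfrac{10}9\delta\varphi\Bigl(5\delta^2c\,\omega_2-\frac\lambda c\Bigr).
\end{equation}
Both expressions agree at $t=\frac73$. Now, for $0<\delta\leq\frac12$ and $\mu\geq1$, we define
\begin{align*}
\eta^\delta&=\Bigl(\frac{f\,\Omega_+}{\delta},\ \frac{\Omega_-}{f\delta},\ 2\delta\omega_1-\gamma\,\df l\Bigr),\\
\ov\eta^\mu&=\bigl(-\varpi-X-\mu\omega_2,\ -\varpi-X+\mu\omega_2,\ \mu\omega_1-\gamma\,\df l\bigr).
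\end{align*}

\begin{lemma}
Both $\eta^\delta$ and $\ov\eta^\mu$ are connections on the whole of $\Sigma$, smooth near $\{c=0\}$.
\end{lemma}

\begin{proof}
The coefficients are continuous and piecewise smooth in $l$. At $l=0$ we have $f=\frac43$ and
\[\Omega_+=-\delta^2X+\delta\lambda-2\delta^3\omega_2,\qquad\Omega_-=\tfrac{16}9(-\delta^2X-\delta\lambda+2\delta^3\omega_2),\]
so Remark~\ref{rmk:gluing} applies to $\eta^\delta$. It clearly applies to $\ov\eta^\mu$.

If $T\geq\frac76$, then $f=1$ and we are in the outer region. Observe that $1-\nu=c^2/(1+\nu)$ and $\varpi-\beta=(\nu c\,\omega_2-c\lambda)/(1+\nu)$. Hence $\eta^\delta+\varpi$ and $\ov\eta^\mu+\varpi$ are combinations of
\[X,\qquad c\lambda=*\,\df\nu,\qquad c\,\omega_2=-\langle\cdot,\xi^\top\rangle,\qquad\cos\alpha\,\omega_2-\sin\alpha\,\omega_1=\langle\cdot,J\zeta\rangle,\]
whose coefficients are smooth functions of $\nu$ and $c\cos\alpha=\langle J\xi^\top,\zeta\rangle$. All of these are smooth at $c=0$.
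\end{proof}

\subsection{The curvature of $\eta^\delta$}
By Remark~\ref{rmk:gauge} it suffices to study the curvature $R$ of $(\Omega_+/\delta,\Omega_-/\delta,2\delta\omega_1)$. By~\eqref{eqn:R},
\begin{equation}\label{eqn:Rdelta}
\delta R_\pm=\mathcal D_\pm\Omega_\pm,\qquad\delta R_\circ=-2\delta^2Tq+\tfrac1{2\delta}\,\Omega_+\wedge\Omega_-.
\end{equation}
Wherever~\eqref{eqn:outer} is used, Lemma~\ref{lem:blocks} and $F_\pm-TF_\pm'=\pm\delta/c$ yield
\begin{equation}\label{eqn:Rpm}
\delta R_\pm=|Y_\pm|^2+\delta^2|\lambda|^2+\rho_\pm+\kappa(\delta\nu+\delta^2c^2),
\end{equation}
where
\[Y_\pm=F_\pm X-F_\pm'\lambda\pm\delta F_\pm\omega_2,\qquad\rho_\pm=2\delta^3\nu(1\mp c)\pm\delta^4c\,(4\mp c).\]
The last term of~\eqref{eqn:Rpm} is nonnegative and will be discarded.

\begin{lemma}\label{lem:outer}
The curvature of $\eta^\delta$ is positive in the outer region.
\end{lemma}

\begin{proof}
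Let $s=\delta c/\nu\leq\frac37$. We have $\delta\leq\nu$, since $\nu\geq\frac73\delta c$ and $\delta\leq\frac12$. Equivalently, $s\leq c$. In terms of $Z=X-\frac c\nu\lambda$ and $U_\pm=\frac1\nu\lambda+F_\pm\omega_2$, we can write $Y_\pm=F_\pm Z\pm\delta U_\pm$ and
\begin{equation}\label{eqn:OmegaZ}
\Omega_\pm=-F_\pm^2Z-\tfrac{\delta^2c}{\nu}\lambda-\delta(\beta\pm2\delta\nu\omega_2)-2\delta^3c\,\omega_2.
\end{equation}
Substituting into~\eqref{eqn:Rdelta}, we get
\[\delta R_\circ=2\delta\,Z\wedge M+2\delta^3cq,\qquad M=m\lambda+j\omega_2,\quad m=\nu+\delta c^2,\quad j=\delta^2\nu c^2.\]

Let $a=x^2F_+$, $b=y^2F_-$, $v=2xy$, $w=a-b$, $e=a+b$ and $\Pi=F_+F_-$. Let also $S=x^2F_+^2+y^2F_-^2=\nu e+\delta cw>0$. Note that $(v,w)\neq(0,0)$, $e^2=w^2+\Pi v^2$ and $S(x^2+y^2)=w^2+\nu^2v^2$. The minimum in $Z$ of $x^2|Y_+|^2+y^2|Y_-|^2+v\delta R_\circ$, multiplied by $S/\delta^2$, equals
\[v^2|\lambda+\Pi\omega_2|^2-v^2|M|^2+2v\,M\wedge(aU_+-bU_-)+2v\delta cqS.\]
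Expanding and adding the remaining terms of~\eqref{eqn:Rpm}, with $g=m^2-\nu^2$,
\begin{equation}\label{eqn:quadratic}
\begin{split}
\frac{SR}\delta\geq{}&\bigl(w^2+(1-g)v^2\bigr)|\lambda|^2+2v^2(\Pi-jm)z-2vEq\\
&+v^2(\Pi^2-j^2)+\delta^{-2}S(x^2\rho_++y^2\rho_-),
\end{split}
\end{equation}
where $E=(\Pi+\delta c^2(\nu-\delta))w+\delta^2c^3e$. As $e\leq|w|+\nu|v|$, we have $|E|\leq\Pi_1|w|+jc|v|$ with $\Pi_1=\Pi+\delta\nu c^2$. Also $g=\delta\nu c^2(2+sc)\leq\frac12$, since $\nu c^2\leq\frac25$.

We claim that the last term of~\eqref{eqn:quadratic} is at least $\delta\nu^3(v^2+w^2)$. Write $\rho_\pm=\delta^3\nu r_\pm$, where $r_\pm=2(1\mp c)\pm s(4\mp c)$. From $s\leq\min\{c,\frac37\}$ it follows that $r_0=\min\{r_+,r_-\}\geq\max\{\nu^2,2s\}$. Therefore
\begin{align*}
S(x^2r_++y^2r_-)&=a^2r_++b^2r_-+\tfrac{v^2}4(F_+^2r_-+F_-^2r_+)\\
&\geq r_0w^2+\tfrac{\nu^2v^2}4\bigl(2(1-s^2)r_0+4+6sc-12s^2-2s^3c\bigr)\\
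&\geq\nu^2w^2+\tfrac{\nu^2v^2}4(4+3s-7s^2)\geq\nu^2(v^2+w^2),
\end{align*}
which is the claim.

Hence the right-hand side of~\eqref{eqn:quadratic} is positive for all $\lambda$ if
\[\bigl(w^2+(1-g)v^2\bigr)\bigl(v^2(\Pi^2-j^2)+\delta\nu^3(v^2+w^2)\bigr)-v^4(\Pi-jm)^2-v^2(\Pi_1|w|+jc|v|)^2\]
is positive. We have $\Pi=\nu^2(1-s^2)$, $\Pi_1=\nu^2(1-s^2+sc)$, $j=s^2\nu^3$ and $m=\nu(1+sc)$. Dividing by $\delta\nu^3$, the expression becomes $w^4+C_2v^2w^2-2C_3|v^3w|+C_4v^4$, where
\begin{align*}
C_2&=\nu^2\bigl(2-sc(2+sc)-s^3c\bigr)+c^2(2s^2-sc)\geq-\tfrac18,\\
C_3&=(1-s^2+sc)\,s\nu c^2\leq\tfrac54\cdot\tfrac12\cdot\tfrac25=\tfrac14,\\
C_4&=1-\nu^2c^2\bigl((2+sc)(1-s^2)^2-s^2+2s^4\bigr)-4\nu^2s^3c\geq1-\nu^2c^2(2+s)\geq\tfrac38.
\end{align*}
We used $s\leq c$ in the last line. So the expression is at least
\[\bigl(w^2-\tfrac14v^2\bigr)^2+v^2\bigl(\tfrac38w^2-\tfrac12|vw|+\tfrac5{16}v^2\bigr)>0.\qedhere\]
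\end{proof}

\begin{lemma}\label{lem:inner}
The curvature of $\eta^\delta$ is positive in the inner region.
\end{lemma}

\begin{proof}
Here $0\leq t\leq\frac73$. Let $\eps=\delta^2c^2$ and $\wh\eps=\eps(4+t^2)$. From $\delta\leq\frac12$ and $c^2=1-\eps t^2$ we get
\begin{equation}\label{eqn:c}
\wh\eps\leq1,\qquad c>0.65,\qquad\tfrac12\eps t^2\leq\tfrac1c-1\leq\tfrac18t^2.
\end{equation}
In this region $Y_-$ will denote $FX-F'\lambda-\delta F\omega_2$ for $F=\frac43\delta c$. We rescale by setting
\[\lambda=\eps\ell,\qquad\ell=-\wh q\,\omega_1+\wh z\,\omega_2,\qquad Y_\pm=\delta^2c\,\wh Y_\pm,\qquad R=\delta^3c^2\wh R.\]

\emph{Step 1: the diagonal terms.} By~\eqref{eqn:Rpm}, $\wh R_+\geq|\wh Y_+|^2+\eps|\ell|^2+3$. Apply Lemma~\ref{lem:blocks} to~\eqref{eqn:inner}. The coefficient of $\kappa$ in $\delta R_-$ is $\frac{16}9\delta^2c^2+\delta\nu(1-\frac c3+\frac{10}9\varphi)\geq0$, and we find
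\[\wh R_-\geq|\wh Y_-|^2+a|\ell|^2+b\wh z+e,\]
where
\begin{align*}
a&=\tfrac{10}{21c}+\tfrac19\eps(16-3t),\\
b&=-\tfrac8{21}+\tfrac{158}{63}t-\tfrac{20}{21}t^2+\bigl(\tfrac1c-1\bigr)\bigl(\tfrac{20}9\varphi(t-1)-\tfrac{50}{21}\bigr),\\
e&=\tfrac{13}3+\tfrac19\varphi(9+29t+7t^2+10t^3)+\bigl(\tfrac1c-1\bigr)\bigl(\tfrac23+\tfrac19\varphi(58+50t+10t^3)\bigr).
\end{align*}
Using~\eqref{eqn:c}, and treating $t\leq1$ and $t\geq1$ separately for $b$, we obtain
\begin{equation}\label{eqn:abe}
a\geq\tfrac{10}{21}+\tfrac5{21}\wh\eps\geq\tfrac57\wh\eps,\qquad|b|\leq1.4,\qquad e\geq\tfrac{13}3.
\end{equation}

\emph{Step 2: the mixed term.} Eliminating $X$ in favor of $\wh Y_+$, we have
\begin{align*}
\wh Y_-&=\tfrac43\Bigl(\tfrac{\wh Y_++\ell}{1+t}-2\omega_2\Bigr),\\
\Omega_+&=-\delta^3c\,\Bigl(c(1+t)\wh Y_++(1-c)\ell+\bigl(1+(1-c)(1+t)^2\bigr)\omega_2\Bigr),\\
\Omega_-&=-\delta^3c\,\Bigl(\tfrac{16c}{9(1+t)}\wh Y_++n_1\ell+n_0\omega_2\Bigr),
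\end{align*}
with $n_1=1+\frac{10}9\varphi-\frac c3+\frac{16c}{9(1+t)}$ and $n_0=t^2+\frac8{21}t-\frac{16}3+\frac{16}9(1-c)$. Then~\eqref{eqn:Rdelta} gives
\[\wh R_\circ=\sqrt\eps\,\bigl(\wh Y_+\wedge(M_1\ell+M_0\omega_2)+r\wh q\bigr),\]
where
\begin{gather*}
2M_1=(1+t)n_1-\tfrac{16(1-c)}{9(1+t)},\qquad 2M_0=(1+t)\bigl(t^2+\tfrac8{21}t-\tfrac{16}3\bigr)-\tfrac{16}{9(1+t)},\\
2cr=-4t+n_1+(1-c)\bigl((1+t)^2n_1-n_0\bigr).
\end{gather*}
Let $\theta=-\frac38\sqrt\eps M_0$. By the expression of $\wh Y_-$, we can rewrite this as
\begin{equation}\label{eqn:splitinner}
\wh R_\circ=\theta\,\wh Y_+\wedge\wh Y_-+\sqrt\eps\,\bigl(M_2\,\wh Y_+\wedge\ell+\tfrac t4\,\wh Y_-\wedge\ell+r_2\,\wh q\bigr),
\end{equation}
with $M_2=M_1+\frac{M_0}{2(1+t)}-\frac t{3(1+t)}$ and $r_2=r+\frac23t$. Explicitly,
\begin{align*}
M_2&=\tfrac{47}{63}t+\tfrac{t^2}{84}+\tfrac{t(t+5)}{9(1+t)^2}-(1-c)\bigl(\tfrac89-\tfrac{1+t}6+\tfrac8{9(1+t)}\bigr),\\
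r_2&=\tfrac89+\tfrac8{9(1+t)}-\tfrac{11}7t+\bigl(\tfrac1c-1\bigr)r_3,\\
2r_3&=11-\tfrac{11}{63}t^2-\tfrac{10}{21}t^3-(1-c)\bigl(\tfrac{16}9(2+t)-\tfrac13(1+t)^2\bigr).
\end{align*}

\emph{Step 3: the estimates.} The third summand of $M_2$ lies in $[0,\frac{25}{144}]$, and the subtracted term lies in $[0,\frac t2]$. Thus $0\leq M_2\leq0.78\,t+0.18$.

Next, $0<r_3\leq\frac{11}2$, so the last summand of $r_2$ lies in $[0,\frac{11}{16}t^2]$. This gives $|r_2|\leq1.8$ for $t\leq1$, and $|r_2|\leq1.1\,t$ for $t\geq1$.

On $[0,1]$ we have $0<-2M_0<9$, as one sees from $\frac1{1+t}\leq1-\frac t2$. On $[1,\frac73]$ the function $-2M_0$ decreases, with values $6.99\ldots$, $2.30\ldots$ and $-2.8$ at $t=\frac32$, $2$ and $\frac73$.

Define $V_1=\eps M_2^2/(1-\theta^2)$ and $V_2=\eps r_2^2/3$. Since $\theta^2\leq\frac{9M_0^2}{64(4+t^2)}$, we have
\[\frac{V_1}{\wh\eps}\leq\frac{(0.78\,t+0.18)^2}{4+t^2-\frac9{64}M_0^2},\qquad\frac{V_2}{\wh\eps}=\frac{r_2^2}{3(4+t^2)}.\]
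Once $|M_0|$ and $|r_2|$ are replaced by their bounds, these quotients are monotone on each of the following intervals. This gives the upper bounds
\[\begin{array}{c|cccc}
t&[0,1]&[1,\frac32]&[\frac32,2]&[2,\frac73]\\[2pt]\hline
|M_0|&4.5&4.5&3.5&1.4\\
V_1/\wh\eps&0.43&0.54&0.49&0.44\\
V_2/\wh\eps&0.27&0.15&0.21&0.24
\end{array}\]
The first row also shows that $\theta^2+\frac{t^2}{16}<1$. Applying Lemma~\ref{lem:split} to~\eqref{eqn:splitinner}, we get
\begin{align*}
\wh R&\geq3x^2+2xy\sqrt\eps\,r_2\wh q+y^2\bigl((a-V_1)|\ell|^2+b\wh z+e\bigr)\\
&\geq y^2\bigl((a-V_1-V_2)\wh q^{\,2}+(a-V_1)\wh z^{\,2}+b\wh z+e\bigr).
\end{align*}
By~\eqref{eqn:abe} and the table, $a\geq V_1+V_2$ and $a-V_1>0.17>b^2/(4e)$. Hence $\wh R>0$ if $y\neq0$. If $y=0$, then $\wh R\geq3$.
\end{proof}

\subsection{The passage to large parameters}
It remains to treat $\ov\eta^\mu$ and to join $\eta^{1/2}$ to $\ov\eta^1$. These two connections have the same component $\eta_\circ$. Let us write
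\[\Delta_\pm=\eta^{1/2}_\pm-\ov\eta^1_\pm=-p_\pm X+h_\pm\lambda+k_\pm\omega_2.\]
Then $\Delta_+\wedge\Delta_-=X\wedge(m_1\lambda+m_2\omega_2)+m_3q$, where
\[m_1=p_-h_+-p_+h_-,\qquad m_2=p_-k_+-p_+k_-,\qquad m_3=k_+h_--h_+k_-.\]

\begin{lemma}\label{lem:bounds}
For all $l$ we have $0\leq\gamma\leq\frac12$, $\gamma T\leq\frac14$, and
\[-0.9\leq\gamma+m_1\leq2.3,\qquad0.5\leq1+m_2\leq1.57,\qquad|m_3|\leq0.85.\]
\end{lemma}

\begin{proof}
If $T\geq\frac76$, then $f=1$, $\gamma=0$ and $\nu>\frac34$. From~\eqref{eqn:outer} we compute
\[m_1=-2(1-\nu)^2,\qquad m_2=(1-\nu)(\nu^2+2\nu-1),\qquad m_3=\tfrac{c\nu(1-\nu)(3+\nu)}{1+\nu},\]
and the bounds are clear.

Suppose that $T\leq\frac76$, so $\varphi=1-\frac67T$ and $f=1+\frac13\varphi^2$. Let $w=c/f$ and
\begin{gather*}
a=\tfrac32\nu c+2c^2,\qquad b=\tfrac89-\tfrac4{21}T-T^2,\\
e=\tfrac89\nu-\tfrac1{3c}+\bigl(1+\tfrac{10}9\varphi\bigr)(1+T^2).
\end{gather*}
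From~\eqref{eqn:outer} and~\eqref{eqn:inner} we find $\gamma=\frac4{7f}\varphi(1+T^2)$ and
\begin{align*}
p_+&=\tfrac12f(2\nu+c)^2-1,&p_-&=\tfrac89cw-1,\\
h_+&=f\bigl(a-\tfrac1c\bigr)+T,&h_-&=T-we,\\
k_+&=1+T-fc\bigl(T^2+T+\tfrac12\bigr),&k_-&=T-1+wb.
\end{align*}
We claim that these functions take values in the following intervals:
\[\begin{array}{c|ccc}
T&[0,\frac16]&[\frac16,\frac23]&[\frac23,\frac76]\\[2pt]\hline
\gamma&[0.37,\,0.5]&[0,\,0.5]&[0,\,0.36]\\
p_+&[-1/3,\,0.16]&[0,\,1.21]&[0.88,\,1.5]\\
p_-&[-1/3,\,-0.25]&[-0.45,\,-0.25]&[-0.625,\,-0.38]\\
h_+&[1,\,1.9]&[1,\,1.9]&[1,\,1.75]\\
h_-&[-1.5,\,0]&[-1.5,\,0]&[-1.5,\,-0.24]\\
k_+&[0,\,0.5]&[0,\,0.5]&[0,\,0.5]\\
k_-&[-0.43,\,0]&[-0.37,\,0]&[-0.37,\,0]
\end{array}\]
The bounds on $m_1,m_2,m_3$ follow by multiplying out each column. The table itself is checked as follows.
\begin{itemize}
\item The functions $f$ and $\varphi(1+T^2)$ decrease, and the latter is at most $\min\{1,\,1.1-0.7\,T\}$. Splitting also at $T=\frac13$, this gives the row of $\gamma$ and the bound $\gamma T\leq\frac14$.
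\item The function $2\nu+c$ increases. Splitting again at $T=\frac13$ gives the row of $p_+$, except for the bound $-\frac13$. That bound follows from $(2\nu+c)^2\geq1+3T$ and $f\geq\frac43-\frac47T$ on $[0,\frac16]$.
\item We have $f/c\leq\frac1c+\frac\varphi3$ and $f/c^2\leq1+T^2+\frac\varphi3$, and both right-hand sides are convex in $T$. Also $w^{-2}\geq1+T^2+\frac23\varphi^2\geq1.44$. Hence $0.65\leq w\leq\frac56$, and the row of $p_-$ follows.
\item The row of $h_-$ follows from the bounds on $w$ and from
\[\tfrac89\nu+2\bigl(1-\tfrac c3\bigr)T\leq e\leq\tfrac{16}9+\tfrac{19}9T^2-\tfrac{20}{21}T^3.\]
\item The row of $k_-$ follows from the bounds on $w$, the concavity of $b$, and the fact that $w\leq c<0.77$ wherever $b\leq0$.
\item The function $a$ increases from $2$ to $\frac94$ on $[0,\frac13]$ and then decreases, and $0\leq a-\frac1c\leq\frac54$. Thus $h_+\leq\frac54f+T\leq1.9$ on $[0,\frac12]$. For the other bounds write $h_+=a-(\frac1c-T)+(f-1)(a-\frac1c)$, note that $\frac1c-T$ decreases, and split at $T=\frac12,\frac23,\frac34,1$.
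\item Finally, $k_+=c\bigl(\frac12-\frac{1-c}{1+\nu}-\frac13\varphi^2(T^2+T+\frac12)\bigr)$, and the two subtracted terms lie in $[0,0.2]$ and $[0,0.24]$, respectively.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:large}
The curvature $\ov R^\mu$ of $\ov\eta^\mu$ is at least $\frac14\mu^2$ for all $\mu\geq1$. Every convex combination of $\eta^{1/2}$ and $\ov\eta^1$ has positive curvature.
\end{lemma}

\begin{proof}
Let $s_\pm=1\mp\gamma T$ and $Y_\pm=X\pm\frac12(\mu\omega_2-\gamma\lambda)$. Equations~\eqref{eqn:R} and~\eqref{eqn:structure} give $\ov R_\circ^\mu=-\mu X\wedge\omega_2$ and
\[\ov R^\mu_\pm=|Y_\pm|^2+\bigl(s_\pm-\tfrac14\gamma^2\bigr)|\lambda|^2+\bigl(s_\pm-\tfrac12\gamma\mu\bigr)z+\tfrac34\mu^2+\kappa.\]
Given numbers $p$ and $n$, put $B=-\frac14(p\lambda+n\omega_2)$. Then
\[\ov R^\mu_\circ-\tfrac12X\wedge\bigl((p-\gamma)\lambda+(n-\mu)\omega_2\bigr)=\tfrac12Y_+\wedge Y_-+(Y_++Y_-)\wedge B.\]
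Lemma~\ref{lem:split} therefore yields
\begin{equation}\label{eqn:Q}
\ov R^\mu-xy\,X\wedge\bigl((p-\gamma)\lambda+(n-\mu)\omega_2\bigr)\geq x^2Q_++y^2Q_-,
\end{equation}
where $Q_\pm=a_\pm|\lambda|^2+b_\pm z+e$ and
\[a_\pm=s_\pm-\tfrac{\gamma^2}4-\tfrac{p^2}{12},\qquad b_\pm=s_\pm-\tfrac{\gamma\mu}2-\tfrac{pn}6,\qquad e=\tfrac34\mu^2-\tfrac{n^2}{12}.\]
Recall that $\frac34\leq s_+\leq1\leq s_-\leq\frac54$. Taking $p=\gamma$ and $n=\mu$, we have $a_\pm\geq s_\pm-\frac1{12}$, $|b_\pm|\leq s_\pm\mu$ and $e=\frac23\mu^2$. Hence $Q_\pm\geq\frac14\mu^2$, which proves the first assertion.

Let $R$ be the curvature of $\eta^{1/2}$. By~\eqref{eqn:R}, the curvature of $\vartheta\eta^{1/2}+(1-\vartheta)\ov\eta^1$ equals
\[\vartheta R+(1-\vartheta)^2\ov R^1+\vartheta(1-\vartheta)\bigl(\ov R^1-xy\,\Delta_+\wedge\Delta_-\bigr).\]
By Lemmas~\ref{lem:outer} and~\ref{lem:inner}, it suffices to show that the last parenthesis is nonnegative. Take $\mu=1$, $p=\gamma+m_1$ and $n=1+m_2$ in~\eqref{eqn:Q}. We need $Q_\pm>0$ and $Q_+Q_-\geq\frac14m_3^2q^2$. By Lemma~\ref{lem:bounds}, $e\geq0.544$ and $\frac12|m_3|\leq0.425$.

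If $p\leq0$, then $a_\pm\geq s_\pm-0.13$ and $0\leq b_\pm\leq s_\pm+0.236$. Minimizing in $z$, we get $Q_+\geq0.62\,q^2+0.1$ and $Q_-\geq0.87\,q^2+0.05$.

If $p\geq0$, then $a_\pm\geq s_\pm-\frac1{16}-\frac{p^2}{12}$ and $|b_\pm|\leq s_\pm-\frac p{12}$. The inequality $(s-\frac p{12})^2\leq1.6\,(s-\frac1{16}-\frac{p^2}{12})$ holds at the vertices of $[\frac34,\frac54]\times[0,2.3]$, so it holds on the whole rectangle by convexity. Thus $Q_+\geq0.24\,q^2+0.14$ and $Q_-\geq0.49\,q^2+0.14$.

Since $(A_1q^2+B_1)(A_2q^2+B_2)\geq(\sqrt{A_1B_2}+\sqrt{A_2B_1})^2q^2$, in both cases $Q_+Q_-\geq(0.44\,q)^2$, and we are done.
\end{proof}

We can now put the pieces together. Define
\[\eta^{(\sigma)}=\begin{cases}
\eta^\sigma&\text{if }0<\sigma\leq\frac12,\\
(\frac32-\sigma)\,\eta^{1/2}+(\sigma-\frac12)\,\ov\eta^1&\text{if }\frac12\leq\sigma\leq\frac32,\\
\ov\eta^{\,\sigma-1/2}&\text{if }\sigma\geq\frac32.
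\end{cases}\]
The coefficients are continuous and piecewise smooth in $(\sigma,l)$.

\begin{proposition}\label{prop:family}
Given $\delta>0$, there are constants $c_0,C_0>0$ such that, for all $\sigma\geq\delta$, the curvature of $\eta^{(\sigma)}$ satisfies $R^{(\sigma)}\geq c_0\sigma^2$, and $|\p_\sigma\eta^{(\sigma)}|\leq C_0$. Both bounds hold on each closed piece on which the coefficients are smooth.
\end{proposition}

\begin{proof}
For $\sigma\geq\frac32$ this follows from Lemma~\ref{lem:large} and $\p_\sigma\eta^{(\sigma)}=-\langle\cdot,J\zeta\rangle$. For $\sigma\leq\frac32$, the variables $\sigma,\alpha,l,X,\lambda$ range over a compact set. On each of the finitely many closed pieces, $R^{(\sigma)}$ and $\p_\sigma\eta^{(\sigma)}$ are continuous functions of these variables, including at $l=\frac\pi2$. Moreover, $R^{(\sigma)}>0$ by Lemmas~\ref{lem:outer}, \ref{lem:inner} and~\ref{lem:large}.
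\end{proof}

\section{Characterization of complete stable surfaces}\label{sec:char}

\begin{theorem}\label{thm:liouville}
Let $\Sigma$ be a complete $H$-surface in $\E(\kappa,\tau)$ with $4H^2+\kappa\geq0$ and $H^2+\tau^2>0$. If $u>0$ satisfies $Lu=0$, then $\nu$ is a constant multiple of $u$.
\end{theorem}

\begin{proof}
We can assume that $\Sigma$ is simply-connected. If it is compact, then $u$ spans the kernel of $L$ and there is nothing to prove. So let $\Sigma$ be diffeomorphic to $\R^2$.

By the Daniel correspondence~\cite[Theorem~5.2]{Dan}, $\Sigma$ admits an isometric minimal immersion in $\E(4H^2+\kappa,\sqrt{H^2+\tau^2})$ with the same angle function. It also has the same Jacobi operator, namely
\begin{equation}\label{eqn:L}
L=\Delta-2K+4H^2+\kappa+(\kappa-4\tau^2)\nu^2.
\end{equation}
After a homothety we are in the setting of Section~\ref{sec:structure}. Suppose that $\nu/u$ is not constant.

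\emph{Step 1: a small disk.} Replacing $\xi$ by $-\xi$ if necessary, there is a smooth closed disk $D_0$ on which $0<\nu<1$ and $\psi=\log(u/\nu)$ is not constant. On $D_0$ we have $Z=X-\frac c\nu\lambda=*\,\df\psi$. The equations $Lu=L\nu=0$ give $\mathrm{div}(\nu^2\nabla e^\psi)=0$, that is, $-\df(\nu^2Z)=\nu^2|\nabla\psi|^2$.

For small $\delta$ the disk $D_0$ lies in the outer region. After undoing the change of Remark~\ref{rmk:gauge}(2), equation~\eqref{eqn:OmegaZ} shows that $\eta^\delta$ is given on $D_0$ by $\df\alpha=-\delta^{-1}\nu^2Z+O(1)$. Stokes' theorem yields
\[\Phi_{D_0}(\alpha)-\alpha=\frac1\delta\int_{D_0}\nu^2|\nabla\psi|^2+O(1)\qquad\text{as }\delta\to0,\]
uniformly in $\alpha$. We fix $\delta\leq\frac12$ so that $\Phi_{D_0}(\alpha)>\alpha+2\pi$ for all $\alpha$. This inequality also holds in the original fiber coordinate.

\emph{Step 2: a large disk.} Let $c_0$ and $C_0$ be given by Proposition~\ref{prop:family} for this $\delta$, and put $\epsilon_0=c_0/(2C_0)$. Since $\Sigma$ is complete and diffeomorphic to $\R^2$, there is a smooth closed disk $D\supset D_0$ with $\mathrm{dist}(D_0,\p D)\geq(\epsilon_0\delta)^{-1}$. Given any $\sigma_1\geq\frac32$, define a function $\sigma$ on $\Sigma$ by
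\[\frac1\sigma=\min\Bigl\{\frac1\delta,\ \frac1{\sigma_1}+\epsilon_0\,\mathrm{dist}(\cdot,\p D)\Bigr\}.\]
Then $\sigma=\delta$ on $D_0$, $\sigma=\sigma_1$ on $\p D$, and $|\df\sigma|\leq\epsilon_0\sigma^2$.

Let $\eta$ be the connection which equals $\eta^{(\sigma(p))}$ at each point $p$. It is locally Lipschitz, and its curvature is almost everywhere
\[R^{(\sigma)}+\df\sigma\wedge\p_\sigma\eta^{(\sigma)}\geq\tfrac12c_0\delta^2.\]
By Step~1 and Proposition~\ref{prop:holonomy}, $D$ makes a full turn for $\eta$, whatever the value of $\sigma_1$.

\emph{Step 3: the boundary.} Fix a global frame on $D$, and let $\Gamma$ parametrize $\p D$ positively by arc length. Let $\alpha_0$ be a continuous determination of the angle of the outer conormal $\zeta_0$. It increases by $2\pi$ along $\Gamma$, and $J\zeta_0=\Gamma'$. Along $\p D$ we have
\[\eta=\eta^{(3/2)}-(\sigma_1-\tfrac32)\langle\cdot,J\zeta\rangle.\]
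Hence, if $\sigma_1$ is large enough, $\eta(\Gamma')<\alpha_0'$ at $\alpha=\alpha_0$ all along $\Gamma$. The horizontal lift starting at $\alpha_0(0)$ then stays strictly below $\alpha_0$, so $\Phi_D(\alpha_0(0))<\alpha_0(0)+2\pi$. This contradicts Step~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $H=\tau=0$, then $\kappa>0$ and $3H^2+\kappa>\tau^2$, so $\Sigma$ is a slice by~\cite{Ros}. Otherwise, Theorem~\ref{thm:liouville} shows that $\nu$ either vanishes identically or has no zeros.

In the first case $\Sigma$ is a vertical cylinder over a complete curve of geodesic curvature $2H$. It is flat, and $L=\Delta+4H^2+\kappa$ by~\eqref{eqn:L}. Stability then forces $4H^2+\kappa=0$.

In the second case we apply~\cite[Theorem~1]{MR}, which builds on~\cite{DH,FM,HRS,MaPR}. It states that a complete $H$-surface transversal to $\xi$ is either a slice of $\s^2(\kappa)\times\R$ or a vertical graph with $4H^2+\kappa\leq0$, and that the graph is entire if $4H^2+\kappa=0$.
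\end{proof}

We finish with two consequences.

\begin{corollary}
Suppose that $4H^2+\kappa>0$ and $H^2+\tau^2>0$. Then there is a constant $C=C(H,\kappa,\tau)$ such that no stable $H$-surface in $\E(\kappa,\tau)$ contains a relatively compact intrinsic ball of radius $C$ disjoint from its boundary. In particular, complete $H$-surfaces of finite index are compact.
\end{corollary}

\begin{proof}
Otherwise, take such balls with radii tending to infinity and move their centers to a fixed point. By the curvature estimate of~\cite{RST} and the Harnack inequality, a subsequence of the surfaces and of their normalized positive Jacobi functions converges locally. The limit is a complete simply-connected $H$-surface with a positive Jacobi function, which contradicts Theorem~\ref{thm:main}. The last assertion holds because a surface of finite index is stable outside a compact set~\cite{FC}.
\end{proof}

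The next result was proved for parabolic surfaces in $\Nil$ and right-invariant fields in~\cite{MaPR,MN}.

\begin{corollary}
Let $\Sigma$ be a complete $H$-surface in $\E(\kappa,\tau)$ with $4H^2+\kappa=0$. If $\Sigma$ is transversal to a Killing field $V$ which is not a multiple of $\xi$, then it is either a vertical cylinder or an entire graph invariant under a $1$-parameter group of isometries.
\end{corollary}

\begin{proof}
The Jacobi function $\langle V,N\rangle$ has no zeros, so $\Sigma$ is stable. Note that $H^2+\tau^2>0$, because $\kappa\neq4\tau^2$. By Theorem~\ref{thm:liouville}, $\nu=k\langle V,N\rangle$ for some $k\in\R$. Thus the nonzero Killing field $\xi-kV$ is tangent to $\Sigma$, and we conclude by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
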